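\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\per}{\operatorname{per}}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}

\title{Sampling and counting matchings in polylogarithmic parallel time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random matching need not be built sequentially. We prove that the matchings of any graph with polynomially bounded edge weights can be approximately sampled and counted in time $O(\log^2 n)$ on polynomially many processors. The same holds for perfect matchings whenever near-perfect matchings outnumber them by at most a polynomial factor. This puts the Jerrum--Sinclair approximation scheme for the permanent in RNC.

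The algorithm crosses a matching with an independent one drawn at slightly smaller edge weights. The key estimate is that one crossover contracts KL-divergence by an absolute constant, on every graph.

There are three applications: permanents of dense graphs and lattices, sampling perfect matchings of planar bipartite graphs with arbitrary weights, and the ferromagnetic Ising model in zero field.
\end{abstract}

\section{Introduction}

The usual ways of generating a random matching make one small decision at a time. Alimohammadi, Diaconis, Roghani and Saberi \cite{ADRS} study sequential importance sampling, which adds edges one by one. By bounding a KL-divergence, they show that polynomially many samples estimate the permanent of a dense bipartite graph. The Markov chains of Jerrum and Sinclair \cite{JS} and of Jerrum, Sinclair and Vigoda \cite{JSV} change a few edges per step.

Is this sequential behavior necessary? A perfect matching can be \emph{found} in RNC, that is, in randomized polylogarithmic time on polynomially many processors \cite{MVV}. Whether a \emph{random} matching can be generated in RNC is a long-standing question \cite{Teng,AHSS}. It has been open even for planar graphs, where exact counting is in NC. Section~\ref{sec:back} reviews what is known. This paper gives a positive answer in all the cases treated by Jerrum and Sinclair, and for planar bipartite graphs.

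Let $G$ have $n\ge2$ vertices and edge weights $w_e>0$. Write $w(M)=\prod_{e\in M}w_e$ and $W=\sum_e w_e$. Throughout, $0<\epsilon<1/2$. To \emph{sample} means to output a random object within total variation distance $\epsilon$ of the target. To \emph{approximate} a number means to estimate it within a factor $1\pm\epsilon$, with probability at least $1-\epsilon$.

\begin{theorem}\label{thm:main}
Let $G$ be any graph and put $N=n(1+W)/\epsilon$. In time $O(\log^2N)$ on $N^{O(1)}$ processors, one can sample a matching of $G$ with probability proportional to $w(M)$, and approximate $\sum_M w(M)$.
\end{theorem}

Let $Z_k$ be the total weight of the matchings that leave exactly $2k$ vertices unmatched. For a bipartite graph with sides of equal size, $Z_0$ is the permanent of the weight matrix.

\begin{theorem}\label{thm:perfect}
Suppose $Z_0>0$ and we are given $r\ge1$ with $Z_1\le rZ_0$. Put $N=n(1+rW)/\epsilon$. In time $O(\log^2N)$ on $N^{O(1)}$ processors, one can sample a perfect matching with probability proportional to $w(M)$, and approximate $Z_0$.
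\end{theorem}

Neither theorem assumes that $G$ is bipartite, dense, or of bounded degree.

The algorithm runs on a ladder of $O(\log N)$ weights, consecutive ones differing by a constant factor. Its only move takes two matchings from neighboring rungs and exchanges components of their symmetric difference. When the edge weights are equal on the two rungs, symmetry shows that such a move loses information. Here they differ by a constant factor, so the two distributions can be almost mutually singular, and no direct comparison is available. We therefore reveal the symmetric difference one path at a time. Each path is the transcript of a two-player protocol, and on a single path the two rungs differ by a bounded factor. An interpolation with quadratic polynomials shows that the cut-and-paste property of protocols survives this perturbation.

Two limitations should be stated. The exponent in the processor count is a very large constant, so the result is theoretical. Also, we do not prove that the permanent of \emph{every} nonnegative matrix can be approximated in RNC. Theorem~\ref{thm:scaling} reduces that question to estimating one row of minors within a polynomial factor.

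Section~\ref{sec:notation} collects notation and background. Section~\ref{sec:alg} gives the algorithm and proves the two theorems. Section~\ref{sec:app} contains the applications, and Appendix~\ref{sec:impl} the implementation.

\section{Notation and Background}\label{sec:notation}

\subsection{Graph Notation}
Let $u(M)$ be the number of vertices that the matching $M$ leaves unmatched. For $x>0$, let $\mu_x$ be the probability distribution on matchings with
\[\mu_x(M)\propto w(M)\,x^{u(M)}.\]
The target in Theorem~\ref{thm:main} is $\mu_1$. The symmetric difference of two matchings $M,M'$ is a disjoint union of alternating paths and cycles. To \emph{exchange} one of these components is to give its $M$-edges to $M'$ and its $M'$-edges to $M$. The \emph{type} $k\in\{0,1,2\}$ of a path is the number of its ends that are unmatched in $M'$. Its other $2-k$ ends are unmatched in $M$.

Running times are for a randomized PRAM with unit-cost arithmetic. Counting bit operations costs a further polylogarithmic factor in $N$ and the input length.

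\subsection{Background on KL-divergence}
For $a,b\ge0$ let $\psi(a,b)=a\log(a/b)-a+b$, with $\psi(0,b)=b$ and $\psi(a,0)=\infty$ for $a>0$. This function is nonnegative and homogeneous of degree one. For measures $Q,P$ on a finite set, put
\[D(Q\|P)=\sum_o\psi\big(Q(o),P(o)\big).\]
For probability measures this is the KL-divergence. We use its convexity, the data processing inequality, and Pinsker's inequality. By homogeneity, for every positive function $\zeta$,
\begin{equation}\label{eq:hom}
D(\zeta Q\|\zeta P)\le(\max\zeta)\,D(Q\|P).
\end{equation}

Suppose that $Q\ll P$ are measures on the leaves of a finite rooted tree. The mass of a node is the mass of the leaves below it. For a set $\cS$ of internal nodes, define
\[D_\cS(Q\|P)=\sum_{s\in\cS:\,Q(s)>0}\ \sum_{c\text{ child of }s}\psi\Big(Q(c),\,Q(s)\frac{P(c)}{P(s)}\Big).\]
By the chain rule, $D(Q\|P)$ equals $\psi(Q(\mathrm{root}),P(\mathrm{root}))$ plus this expression summed over all internal nodes. In particular,
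\begin{equation}\label{eq:chain}
0\le D_\cS(Q\|P)\le D(Q\|P).
\end{equation}

\subsection{Background on Permanents and Parallel Sampling}\label{sec:back}
Jerrum and Sinclair \cite{JS} gave polynomial-time algorithms for the problems in Theorems~\ref{thm:main} and~\ref{thm:perfect}. The condition on $Z_1/Z_0$ was removed for bipartite graphs in \cite{JSV}, and recently for general graphs \cite{OAI}. Recent sequential results include an $\widetilde O(n^3)$ algorithm for the permanent \cite{CGVY}, a near-linear sampler for matchings at fixed activity \cite{MY}, and a deterministic algorithm for dense graphs \cite{Yi}.

Much less is known in parallel. Teng \cite{Teng} showed that following the trajectory of the standard chain is P-complete. Anari, Hu, Saberi and Schild \cite{AHSS} sampled arborescences in RNC and asked for the same for planar perfect matchings. Anari, Gao and Rubinstein \cite{AGR} obtained time $\widetilde O(n^{1/3})$ for that problem. The method of \cite{Auto} lowers the exponent, but it remains positive.

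Several ingredients below have a history. Exchanging components between two matchings is a classical device \cite{HL,JS}. Crossover dynamics on matchings were studied by Rabinovich, Sinclair and Wigderson \cite{RSW}, and entropy production under recombination by Caputo and Sinclair \cite{CS}. Cluster exchanges between copies at different temperatures go back to Swendsen and Wang \cite{SW}. As we recall it, the algorithm of \cite{OAI} also exchanges cycles between copies on a ladder of weights. Lemma~\ref{lem:cut} is a perturbed entropy version of the cut-and-paste arguments of Bar-Yossef, Jayram, Kumar and Sivakumar \cite{BJKS}. What is new here is contraction across a constant ratio of weights, which is what allows the ladder to be short.

\section{A Crossover Algorithm for Sampling Matchings}\label{sec:alg}

\subsection{Algorithm for General Graphs}
Fix a rational absolute constant $\lambda>1$, close to $1$, to be chosen in Section~\ref{sec:kl}. In the following move, $M$ is meant to approximate $\mu_x$ and $M'$ to approximate $\mu_{\lambda x}$.

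\medskip
\noindent\textbf{Algorithm 1: $\mathrm{Cross}(M,M')$.}
\begin{enumerate}
\item Exchange every path of $M\triangle M'$ of type $0$ or $1$. Exchange each path of type $2$ independently with probability $\lambda^{-2}$. Let $M^0$ be what $M$ has become.
\item Let $M^1$ be obtained from $M^0$ by also exchanging all the cycles of $M\triangle M'$.
\item Output $M^0$ or $M^1$, each with probability $1/2$.
\end{enumerate}

\begin{prop}\label{prop:stat}
Let $M\sim\mu_x$ and $M'\sim\mu_{\lambda x}$ be independent. Then $M^0$ and $M^1$ both have law $\mu_x$. This remains true if both distributions are conditioned on covering a fixed set $U$ of vertices.
\end{prop}

\begin{proof}
Consider triples consisting of $M$, $M'$ and the set of paths chosen for exchange. Performing the exchanges maps triples to triples and is an involution. It preserves the product of the edge weights, and it preserves the set of vertices covered by both matchings.

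The ends of a path of type $k$ contribute $x^{2-k}(\lambda x)^k$ to the weight of the pair. Multiplying by the probability of exchange gives $x^2,\lambda x^2,x^2$ for $k=0,1,2$. An exchange replaces $k$ by $2-k$, so the involution preserves probability. Exchanging all cycles also preserves probability.
\end{proof}

The next lemma is the main estimate. Its proof is in Section~\ref{sec:kl}.

\begin{lemma}\label{lem:contract}
There are absolute constants $\lambda>1$ and $0<c<1$ with the following property. For any weighted graph and any $x>0$, let $M\sim\nu$ and $M'\sim\nu'$ be independent random matchings. Then the law $\nu^*$ of $\mathrm{Cross}(M,M')$ satisfies
\[D(\nu^*\|\mu_x)\le(1-c)\,D(\nu\|\mu_x)+2\,D(\nu'\|\mu_{\lambda x}).\]
\end{lemma}

Let $J\ge1$ be least with $\lambda^{2J}\ge2W$, and put $x_j=\lambda^{J-j}$ for $0\le j\le J$. Thus $x_J=1$ and $J=O(\log N)$. The sampler has a further parameter $L$.

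\medskip
\noindent\textbf{Algorithm 2: $\mathrm{Sample}(j,t)$.}
\begin{enumerate}
\item If $j=0$, draw $L$ independent edge sets, each containing $e$ independently with probability $w_e/(x_0^2+w_e)$. Output the first one that is a matching, or $\emptyset$ if there is none.
\item If $j>0$ and $t=0$, output $\emptyset$.
\item Otherwise run $M=\mathrm{Sample}(j,t-1)$ and $M'=\mathrm{Sample}(j-1,t-1)$ independently and in parallel. Output $\mathrm{Cross}(M,M')$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d(j,t)$ be the KL-divergence of the law of $\mathrm{Sample}(j,t)$ from $\mu_{x_j}$. The point mass at $\emptyset$ has divergence
\[\log\frac1{\mu_x(\emptyset)}\le\sum_e\log\Big(1+\frac{w_e}{x^2}\Big)\le\frac W{x^2}\]
from $\mu_x$. Hence $d(j,0)\le W$ for $j>0$.

When $j=0$, an edge set conditioned to be a matching has law exactly $\mu_{x_0}$. Each edge set is empty with probability at least $e^{-1/2}>1/2$. By convexity, $d(0,t)\le2^{-L}$.

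We claim that for $0\le t\le L$,
\[d(j,t)\le(1+W)\Big(\frac4c\Big)^j\Big(1-\frac c2\Big)^t.\]
The cases $j=0$ and $t=0$ have just been checked. The others follow by induction from Lemma~\ref{lem:contract}, since $(1-c)+2(c/4)=1-c/2$.

Because $J=O(\log N)$, some $L=O(\log N)$ gives $d(J,L)\le\epsilon^2$. By Pinsker's inequality, $\mathrm{Sample}(J,L)$ is then within $\epsilon/\sqrt2$ of $\mu_1$. The recursion is a binary tree of depth at most $L$, so it has $N^{O(1)}$ nodes. Each level takes time $O(\log N)$ by Appendix~\ref{sec:impl}.

For counting, let $\Xi(\theta)=\sum_Mw(M)\theta^{|M|}$. Choose $\theta_0<\dots<\theta_\ell=1$ with
\[\theta_0=\frac{\epsilon}{10(1+W)},\qquad\frac{\theta_{i+1}}{\theta_i}\le1+\frac1n,\qquad\ell=O(n\log N).\]
Then $1\le\Xi(\theta_0)\le e^{\epsilon/10}$. The ratio $\Xi(\theta_{i+1})/\Xi(\theta_i)$ is the mean of $(\theta_{i+1}/\theta_i)^{|M|}\in[1,e]$ when $M$ is drawn with edge weights $\theta_iw$. Run the sampler with error $N^{-O(1)}$. By Hoeffding's inequality, $N^{O(1)}$ samples estimate all these ratios within $\epsilon/(10\ell)$, with probability at least $1-\epsilon$. All samples are drawn in parallel, and the product of the estimates approximates $\Xi(1)$.
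\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perfect}]
For nonnegative edge weights, the matching polynomial has only real zeros \cite{HL}. So the sequence $Z_k$ is log-concave, and $Z_k\le r^kZ_0$. Multiply every edge weight by $2r$. A random matching is then perfect with probability
\[p=\frac{Z_0}{\sum_kZ_k(2r)^{-k}}\ge\frac12,\]
and given that it is perfect, it has the required law.

To sample, draw $\ell=\lceil\log_2(2/\epsilon)\rceil$ matchings in parallel, each with error $\epsilon/(2\ell)$, and output the first perfect one. To count, estimate $p$ by sampling. Multiply it by the approximate total weight from Theorem~\ref{thm:main}, and divide by $(2r)^{n/2}$.
\end{proof}

\subsection{Bounding the KL-divergence of a Crossover}\label{sec:kl}

We start with a general fact about trees. Multiplying two measures by the same nearly constant function changes their transition probabilities at every node. Nevertheless, it cannot move much of their divergence from one set of nodes to another.

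\begin{lemma}\label{lem:tilt}
There is an absolute constant $C_0\ge1$ with the following property. Let $Q$ and $P>0$ be measures on the leaves of a finite rooted tree, and let $\cS$ be a set of internal nodes. If $\zeta$ is a function on the leaves with $|\zeta-1|\le\delta$, where $0<\delta\le1/100$, then
\[D_\cS(Q\|P)\le C_0\big[D_\cS(\zeta Q\|\zeta P)+\delta^2D(Q\|P)\big].\]
\end{lemma}

\begin{proof}
In this proof $C$ and the constants implied by $\asymp$ are absolute. Put $T=1/(2\delta)$. For $|t|\le T$ let
\[\zeta_t=1+t(\zeta-1)\in[1/2,3/2],\qquad Q_t=\zeta_tQ,\qquad P_t=\zeta_tP.\]
Fix $s\in\cS$ with $Q(s)>0$ and a child $c$ of $s$. Write
\[a_t=Q_t(c),\qquad b_t=Q_t(s)\frac{P_t(c)}{P_t(s)},\qquad z_t=\frac{a_t}{b_t}.\]
We claim that
\begin{equation}\label{eq:local}
\psi(a_0,b_0)\le C\big[\psi(a_1,b_1)+\delta^2\psi(a_T,b_T)+\delta^2\psi(a_{-T},b_{-T})\big].
\end{equation}
Note that $\psi(a_t,b_t)=b_t\,\phi(z_t)$, where $\phi(z)=z\log z-z+1$. The bounds on $\zeta_t$ give $b_t\asymp b_0$ and $z_t\le9z_0$. The bound $|\zeta_1-1|\le1/100$ gives $z_1\ge0.96z_0$.

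Suppose first that $z_0>2$. Since $\phi(z)\asymp z\log z$ for $z\ge1.9$, we get $\phi(z_0)\le C\phi(z_1)$. This proves \eqref{eq:local}.

Suppose now that $z_0\le2$. Then $z_t\le18$, and $\phi(z)\asymp(z-1)^2$ on $[0,18]$. Therefore $\psi(a_t,b_t)\asymp q(t)^2/b_0$ for $|t|\le T$, where
\[q(t)=(a_t-b_t)\frac{P_t(s)}{P(s)}=\frac{Q_t(c)P_t(s)-Q_t(s)P_t(c)}{P(s)}.\]
Masses of nodes are linear in $t$, so $q$ is a polynomial of degree at most two. Interpolating at $1$, $T$ and $-T$ gives
\[q(0)=\frac{T^2}{T^2-1}\,q(1)-\frac{q(T)}{2(T-1)}+\frac{q(-T)}{2(T+1)}.\]
Squaring proves \eqref{eq:local} in this case too.

Finally, sum \eqref{eq:local} over $s$ and $c$. By \eqref{eq:chain} and \eqref{eq:hom}, $D_\cS(Q_{\pm T}\|P_{\pm T})\le\frac32D(Q\|P)$. The lemma follows.
\end{proof}

Fix $0<\delta_0\le1/100$ with $C_0\delta_0^2\le1/2$. Then fix a rational $\lambda>1$ with $\lambda^2\le1+\delta_0$.

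A \emph{protocol} on a finite set $\cX$ is a finite rooted tree in which each node $s$ carries a nonempty rectangle $\cA_s\times\cB_s\subseteq\cX\times\cX$. The root carries $\cX\times\cX$. Each internal node belongs to one of two players. At a node of the first player, the children partition $\cA_s$ and keep $\cB_s$. At a node of the second, they partition $\cB_s$ and keep $\cA_s$.

\begin{lemma}\label{lem:cut}
Consider a protocol on $\cX$ and probability measures $\mu,\mu'$ of full support on $\cX$. Suppose that at every leaf $o$,
\[\zeta(o):=\frac{\mu'(\cA_o)\,\mu(\cB_o)}{\mu(\cA_o)\,\mu'(\cB_o)}\in[1-\delta_0,1+\delta_0].\]
For any probability measures $\alpha,\alpha',\gamma$ on $\cX$, define measures on the leaves by
\[Q(o)=\alpha(\cA_o)\alpha'(\cB_o),\qquad P(o)=\mu(\cA_o)\mu'(\cB_o),\qquad R(o)=P(o)\frac{\gamma(\cB_o)}{\mu(\cB_o)},\]
and put
\[i=\sum_oQ(o)\log\frac{\alpha(\cA_o)}{\mu(\cA_o)},\qquad i'=\sum_oQ(o)\log\frac{\alpha'(\cB_o)}{\mu'(\cB_o)}.\]
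Then $i,i'\ge0$ and $i\le4C_0\,D(Q\|R)+i'$.
\end{lemma}

\begin{proof}
Let $\cS$ be the set of nodes of the first player. Since $Q$ and $P$ come from product measures, telescoping along the path from the root gives $D_\cS(Q\|P)=i$. In the same way, the second player's nodes contribute $i'$. So $i,i'\ge0$ and $D(Q\|P)=i+i'$.

We may assume that $D(Q\|R)<\infty$. Multiplying by $\zeta$ gives
\[(\zeta P)(o)=\mu'(\cA_o)\mu(\cB_o),\qquad(\zeta R)(o)=\mu'(\cA_o)\gamma(\cB_o).\]
Both come from product measures with the same first factor. So at each $s\in\cS$ with $Q(s)>0$, they have the same transition probabilities $\mu'(\cA_c)/\mu'(\cA_s)$. By \eqref{eq:chain} and \eqref{eq:hom},
\[D_\cS(\zeta Q\|\zeta P)=D_\cS(\zeta Q\|\zeta R)\le D(\zeta Q\|\zeta R)\le2D(Q\|R).\]
Lemma~\ref{lem:tilt} now gives $i\le2C_0D(Q\|R)+\frac12(i+i')$.
\end{proof}

We can now prove the contraction. The idea is to measure the information $I$ about $M$ that is carried by the paths of $M\triangle M'$. The output $M^1$ remembers nothing else about $M$, while the output $M^0$ loses a constant fraction of $I$.

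\begin{proof}[Proof of Lemma~\ref{lem:contract}]
Put $y=\lambda x$, $d=D(\nu\|\mu_x)$ and $d'=D(\nu'\|\mu_y)$. Consider triples consisting of $M$, $M'$ and the choices made in Step 1 of Algorithm 1. Let $\mathbf Q$ be their law when $(M,M')\sim\nu\otimes\nu'$, and $\mathbf P$ their law when $(M,M')\sim\mu_x\otimes\mu_y$. Let $d_0$ and $d_1$ be the divergences from $\mu_x$ of the $\mathbf Q$-laws of $M^0$ and $M^1$. By convexity,
\begin{equation}\label{eq:avg}
D(\nu^*\|\mu_x)\le\tfrac12(d_0+d_1).
\end{equation}

\emph{Revealing the paths.} Go through the vertices in a fixed order, with one round for each. In the round for $v$, do nothing if $v$ has already been removed. Otherwise, ask whether $v$ is covered by $M$, and whether it is covered by $M'$.
\begin{itemize}
\item If it is covered by both, record this and keep $v$.
\item If it is covered by neither, remove $v$.
\item If it is covered by exactly one, reveal the path of $M\triangle M'$ that starts at $v$. Do this by asking the two matchings in turn for the partner of the latest vertex, until one reports that there is none. Then reveal whether the path is exchanged, and remove its vertices.
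\end{itemize}

Let $H$ be the history after some number of rounds. Let $V_H$ be the set of vertices not yet removed, and $U_H\subseteq V_H$ the set of those recorded as covered by both. No edge of $M$ or $M'$ joins $V_H$ to a removed vertex. Let $\cX_H$ be the set of matchings of $G[V_H]$ that cover $U_H$.

The history fixes each matching on the removed vertices. It says nothing about the restrictions $M_H,M'_H$ to $V_H$ except that both lie in $\cX_H$. So, given $H$, these restrictions are independent under both $\mathbf P$ and $\mathbf Q$. Call their laws $\mu_H,\mu'_H$ under $\mathbf P$, and $\alpha_H,\alpha'_H$ under $\mathbf Q$. Here $\mu_H$ and $\mu'_H$ are the distributions $\mu_x$ and $\mu_y$ of the graph $G[V_H]$, conditioned on covering $U_H$.

The questions asked in the next round, other than the one about the exchange, form a protocol on $\cX_H$. We check the hypothesis of Lemma~\ref{lem:cut} for $\mu_H,\mu'_H$. At a leaf where no path is revealed, $\cA_o=\cB_o$, so $\zeta(o)=1$. Suppose the leaf reveals a path $\pi$ of type $k$. Then $\cA_o$ and $\cB_o$ consist of the matchings that agree on the vertices of $\pi$ with $M$ and with $M'$, respectively. The two events allow the same completions outside $\pi$. Hence
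\[\frac{\mu_H(\cA_o)}{\mu_H(\cB_o)}=\frac{w(\pi\cap M)}{w(\pi\cap M')}\,x^{2-2k},\qquad
\frac{\mu'_H(\cA_o)}{\mu'_H(\cB_o)}=\frac{w(\pi\cap M)}{w(\pi\cap M')}\,y^{2-2k}.\]
So $\zeta(o)=\lambda^{2-2k}$, which lies within $\delta_0$ of $1$.

Let $i_H,i'_H$ be the quantities of Lemma~\ref{lem:cut} for this round, with inputs $\alpha_H,\alpha'_H$. Let $I$ and $I'$ be the $\mathbf Q$-expectations of their sums over all rounds. Write $F$ for the final history. Its conditions on $(M,M')$ form a rectangle $\cA_F\times\cB_F$, and telescoping gives
\[I=\E_{\mathbf Q}\log\frac{\nu(\cA_F)}{\mu_x(\cA_F)},\qquad I'=\E_{\mathbf Q}\log\frac{\nu'(\cB_F)}{\mu_y(\cB_F)}.\]
It follows that
\begin{equation}\label{eq:split}
d=I+\E_{\mathbf Q}D(\alpha_F\|\mu_F),\qquad d'=I'+\E_{\mathbf Q}D(\alpha'_F\|\mu'_F).
\end{equation}
In particular, $I\le d$ and $I'\le d'$.

\emph{The output $M^1$.} At the end, every path has been removed. What remains consists of cycles and common edges, where $M^1$ agrees with $M'$. So $M^1$ is a function of $(F,M'_F)$. Under $\mathbf P$ it has law $\mu_x$, by Proposition~\ref{prop:stat}. Data processing and \eqref{eq:split} give
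\begin{equation}\label{eq:one}
d_1\le I+I'+\E_{\mathbf Q}D(\alpha'_F\|\mu'_F)=I+d'.
\end{equation}

\emph{The output $M^0$.} Let $g$ be the density, with respect to $\mu_x$, of the $\mathbf Q$-law of $M^0$. By Proposition~\ref{prop:stat}, $\mathbf R=g(M^0)\,\mathbf P$ is a probability measure. Also $\mathbf Q\ll\mathbf R$, and
\begin{equation}\label{eq:drop}
D(\mathbf Q\|\mathbf R)=d+d'-d_0.
\end{equation}
We bound the left side from below, one round at a time.

A history $H$ determines the part $K_H$ of $M^0$ on the removed vertices. Apply Proposition~\ref{prop:stat} to $G[V_H]$ and $U_H$. It shows that under $\mathbf P$, given $H$, the rest of $M^0$ has law $\mu_H$. Therefore
\[\mathbf R(H)=\mathbf P(H)\,\bar g(H),\qquad\text{where }\ \bar g(H)=\sum_{X\in\cX_H}\mu_H(X)\,g(K_H\cup X).\]
Fix $H$ with $\mathbf Q(H)>0$, so that $\bar g(H)>0$. Define a probability measure on $\cX_H$ by
\[\gamma_H(X)=\mu_H(X)\,g(K_H\cup X)/\bar g(H).\]

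For a leaf $o$ of the next round, let $H^o$ be the history in which $o$ occurs and its path, if it has one, is exchanged. Let $p_o\in\{1,\lambda^{-2}\}$ be the probability of that exchange, with $p_o=1$ if there is no path. An exchange gives $M^0$ the $M'$-edges of the path. So in all three cases of the round, the passage from $\bar g(H)$ to $\bar g(H^o)$ amounts to conditioning $X$ on $\cB_o$:
\[\frac{\bar g(H^o)}{\bar g(H)}=\frac{\gamma_H(\cB_o)}{\mu_H(\cB_o)}.\]
Let $Q_H,R_H$ be the measures of Lemma~\ref{lem:cut} built from $\mu_H,\mu'_H,\alpha_H,\alpha'_H,\gamma_H$. We have shown that
\[\mathbf Q(H^o\mid H)=p_o\,Q_H(o),\qquad\mathbf R(H^o\mid H)=p_o\,R_H(o).\]

The divergence between the two conditional laws of the next history is a sum of nonnegative terms $\psi$. Keep only the terms that belong to the histories $H^o$. By homogeneity and Lemma~\ref{lem:cut}, the divergence is at least
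\[\lambda^{-2}D(Q_H\|R_H)\ge\kappa\,(i_H-i'_H),\qquad\text{where }\ \kappa=\frac1{4C_0\lambda^2}<1.\]
Sum over the rounds by the chain rule. By data processing, $D(\mathbf Q\|\mathbf R)\ge\kappa(I-I')$. Together with \eqref{eq:drop} and $I'\le d'$, this gives
\begin{equation}\label{eq:zero}
d_0\le d-\kappa I+(1+\kappa)d'.
\end{equation}

\emph{Conclusion.} Combine \eqref{eq:avg}, \eqref{eq:one} and \eqref{eq:zero}, and use $I\le d$:
\[D(\nu^*\|\mu_x)\le\frac{d+(1-\kappa)I}2+\Big(1+\frac\kappa2\Big)d'\le\Big(1-\frac\kappa2\Big)d+2d'.\]
The lemma holds with $c=\kappa/2$.
\end{proof}

\section{Applications}\label{sec:app}

In this section, ``in RNC'' means polylogarithmic time and polynomially many processors, as functions of the input length and $1/\epsilon$.

\subsection{Dense Graphs and Lattices}

The dense graphs of \cite{ADRS} have $m$ vertices on each side and all degrees above $(\frac12+\eta)m$. The exponent in the number of samples there grows as $\eta\to0$. No margin is needed here.

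\begin{corollary}
For bipartite graphs with $m$ vertices on each side and minimum degree at least $m/2$, sampling a uniform perfect matching and approximating the permanent are in RNC.
\end{corollary}

\begin{proof}
We recall the argument of \cite{JS}. A perfect matching exists by Hall's theorem. Suppose a matching misses only $u$ and $v$, and these are not adjacent. Each of them is adjacent to at least $m/2$ of the $m-1$ matched edges, so some matched edge is adjacent to both. Thus every near-perfect matching has an augmenting path of length $1$ or $3$. Each perfect matching arises in this way from at most $m+m(m-1)$ near-perfect ones. Apply Theorem~\ref{thm:perfect} with $r=m^2$.
\end{proof}

The ratio $Z_1/Z_0$ is also polynomially bounded for bipartite vertex-transitive graphs \cite{KRS}. So the same conclusion holds for dimer coverings of tori with even side lengths, in any dimension.

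\subsection{Scaling and Planar Bipartite Graphs}

In general, $Z_1/Z_0$ can be exponentially large. For bipartite graphs this can be repaired by scaling rows and columns, which leaves the distribution of perfect matchings unchanged. We use the scaling of \cite{CGVY}, which builds on the hole weights of \cite{JSV}. Write $A^{ij}$ for the matrix $A$ without row $i$ and column $j$.

\begin{theorem}\label{thm:scaling}
Let $A$ be a nonnegative $m\times m$ matrix with $\per A>0$ and $\per A^{1j}>0$ for all $j$. Suppose we are given numbers $s_j$ with $K^{-1}\le s_j/\per A^{1j}\le K$. Put $N=mK/\epsilon$. In time $O(\log^2N)$ on $N^{O(1)}$ processors, one can sample a perfect matching with the weights $A$, and approximate $\per A$.
\end{theorem}

\begin{proof}
We first check that for all $i,j,k$,
\begin{equation}\label{eq:switch}
A_{ik}\,\per A^{ij}\,\per A^{1k}\le\per A\,\per A^{1j}.
\end{equation}
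For $i=1$ this says that $A_{1k}\per A^{1k}\le\per A$. Let $i\ne1$. Take a matching $M_1$ that misses only row $i$ and column $j$, and a matching $M_2$ that misses only row $1$ and column $k$. The multigraph $M_1+M_2+ik$ consists of cycles and one path of odd length from row $1$ to column $j$. The added edge lies on the path. Otherwise the path would begin and end with edges of $M_1$, although $M_1$ misses column $j$.

Split the path into its two alternating halves, and keep the splitting of the cycles. This gives a perfect matching and a matching that misses only row $1$ and column $j$. The map preserves weight. It is also injective, because the two pieces of the path left after deleting $ik$ can be split between $M_1$ and $M_2$ in only one way. This proves \eqref{eq:switch}.

Now put $\widehat A_{ij}=A_{ij}s_j/\sum_kA_{ik}s_k$. Its rows sum to $1$, so $W=m$. By \eqref{eq:switch},
\[\frac{\per\widehat A^{ij}}{\per\widehat A}=\frac{\per A^{ij}}{\per A}\cdot\frac{\sum_kA_{ik}s_k}{s_j}\le mK^2.\]
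Apply Theorem~\ref{thm:perfect} to $\widehat A$ with $r=m^3K^2$, and undo the scaling.
\end{proof}

\begin{corollary}\label{cor:planar}
Sampling a perfect matching of a planar bipartite graph, with arbitrary nonnegative rational weights and $Z_0>0$, is in RNC.
\end{corollary}

\begin{proof}
The total weight of the perfect matchings of a planar graph can be computed in NC \cite{Vaz}, and deleting vertices preserves planarity. So we can find and delete the edges that lie in no perfect matching of positive weight. The distribution is then a product over the connected components. In each component, every minor $A^{ij}$ has positive permanent \cite[Section 4.1]{LP}. Compute these permanents exactly, and apply Theorem~\ref{thm:scaling} to all components in parallel, with error $\epsilon/n$.
\end{proof}

This answers the question of \cite{AHSS} for bipartite graphs. The proof applies to any class of weighted bipartite graphs that is closed under taking subgraphs and whose permanents can be approximated in RNC within a polynomial factor. For an arbitrary nonnegative matrix, the minors can be estimated once in sequential polynomial time \cite{JSV}. After that, every sample takes polylogarithmic parallel time.

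\subsection{The Ferromagnetic Ising Model}

Let $(V,E)$ be a graph with edge parameters $\tau_e\in[0,1]$. Up to an explicit factor, the partition function of the Ising model in zero field is
\[Z_{\rm Is}=\sum_{\sigma\in\{\pm1\}^V}\ \prod_{uv\in E}(1+\tau_{uv}\sigma_u\sigma_v).\]
Jerrum and Sinclair \cite{JSIsing} approximate it in polynomial time. A parallel sampler for a fixed nonzero external field is given in \cite{CGZZ}.

\begin{corollary}
Approximating $Z_{\rm Is}$ is in RNC, for all graphs and all $\tau_e\in[0,1]$.
\end{corollary}

\begin{proof}
Delete the edges with $\tau_e<\epsilon/(4|E|)$. This changes $Z_{\rm Is}$ by a factor between $e^{-\epsilon/3}$ and $e^{\epsilon/3}$. Expanding the product gives $Z_{\rm Is}=2^{|V|}\sum_F\tau(F)$, where $F$ runs over edge sets with all degrees even and $\tau(F)=\prod_{e\in F}\tau_e$. Replace each vertex of degree greater than $3$ by a path of copies, one for each incident edge, joined by edges with $\tau=1$. The sum over $F$ is unchanged, so we may assume that all degrees are at most $3$.

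We use Fisher's construction \cite{Fisher}. Make one node for each half-edge. Join the nodes at the same vertex by edges of weight $1$, and join the two halves of $e$ by an edge of weight $1/\tau_e$. Given a matching of the new graph, let $F$ be the set of edges $e$ whose halves are not matched to each other. Perfect matchings correspond bijectively to even sets $F$, with weight $\tau(F)/\tau(E)$.

A matching that misses two given nodes is also determined by $F$. If these nodes lie at the same vertex, then $F$ is even. If they lie at distinct vertices $u,v$, then $F$ has odd degree exactly at $u$ and $v$. The total weight of all such $F$, divided by that of the even sets, is the correlation $\E[\sigma_u\sigma_v]\le1$. Hence $Z_1/Z_0$ is at most the square of the number of nodes. The weights are polynomially bounded, so Theorem~\ref{thm:perfect} applies.
\end{proof}

\appendix
\section{An Implementation of Algorithms 1 and 2}\label{sec:impl}

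Store a matching as an array of partners. The graph $M\triangle M'$ has maximum degree two. Pointer jumping therefore tells each vertex, in time $O(\log n)$, whether it lies on a cycle or on a path, and in the second case where the path ends. The end with the smaller label tosses the coin for its path. Each vertex then reads its new partner from $M$ or from $M'$. So one crossover takes time $O(\log n)$ on $O(n)$ processors.

In Step 1 of Algorithm 2, all edges and all trials are handled in parallel, in time $O(\log N)$. The whole recursion uses $N^{O(1)}$ biased coins. Rounding their probabilities to $O(\log N)$ binary digits changes the output by at most $\epsilon/4$ in total variation. Since $1/\sqrt2+1/4<1$, the total error is below $\epsilon$.

\end{document}
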